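\documentclass[12pt]{amsart}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\im}{im}
\newcommand{\db}{\bar\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\tX}{\widetilde X}

\begin{document}

\title[Transcendental Morse inequalities and spherical periods]
{Transcendental Morse inequalities and spherical periods on compact Hermitian manifolds, with applications}
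\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Demailly conjectured that a closed real $(1,1)$-form on a compact complex manifold is cohomologous to a K\"ahler current whenever its Morse integral over the points of index at most one is positive, and that this integral bounds the volume from below. We prove both assertions, in every dimension, for all real combinations of classes with integral periods on $\pi_2$. In particular the conjecture holds for every class on every compact complex manifold whose spherical homology in degree two has rank at most one, for instance on every aspherical one. No K\"ahler, pluriclosed or bounded mass hypothesis is made. As applications, we express the volume as an asymptotic von Neumann dimension, and we obtain the Demailly--P\u aun conjecture for such classes when they have mild singularities.
\end{abstract}

\maketitle
\tableofcontents

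\section{Introduction}

Demailly's holomorphic Morse inequalities \cite{Dem85}, which followed Siu's solution \cite{Siu84} of the Grauert--Riemenschneider conjecture, give an integral criterion for a line bundle on any compact complex manifold to be big. Finding such criteria for transcendental classes is one of the main motivations of Hermitian pluripotential theory; see \cite{DP04,Ch16,GL22,BGL,PSWZ}.

Let $(X,\omega)$ be a compact connected Hermitian manifold of complex dimension $n$, and let $\beta$ be a smooth closed real $(1,1)$-form. Denote by $X(\beta,q)$ the set where $\beta$ is non-degenerate with exactly $q$ negative eigenvalues, and put
$$
X(\beta,\leq q):=\bigcup_{j\leq q}X(\beta,j),\qquad M_q(\beta):=\int_{X(\beta,\leq q)}\beta^n .
$$
This paper is about the following conjecture of Demailly.

\begin{conjecture}[{\cite[Conjecture 10.1(i)]{BDPP}}]\label{conj}
If $M_1(\beta)>0$, then the Bott--Chern class $\{\beta\}$ contains a K\"ahler current, and $\Vol(\{\beta\})\geq M_1(\beta)$.
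\end{conjecture}

For real combinations of Chern classes of line bundles this follows from \cite{Dem85,Bou02}. On K\"ahler manifolds, the weaker version for differences of nef classes was proved by Tosatti \cite{Tos26}, after work of Popovici \cite{Pop16} and Witt Nystr\"om \cite{WN19}. Very recently, Liu--Ma--Marinescu--Qin \cite{LMMQ} proved Conjecture \ref{conj} on projective manifolds and K\"ahler threefolds, among other cases, and on all manifolds of Fujiki class $\mathcal C$ under a non-vanishing hypothesis for the canonical bundle.

These transcendental results assume that $X$ is bimeromorphic to a K\"ahler manifold. In the conjecture, this is part of the conclusion. On Hermitian manifolds, the Monge--Amp\`ere methods of \cite{Ch16,GL22,BGL,PSWZ} produce K\"ahler currents in classes that are already known to be pseudoeffective. They need a pluriclosed metric or the bounded mass property, and Xia--Zhang \cite{XZ26} showed that the latter fails on a Hopf threefold.

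We make no assumption on the metric. Instead we impose a condition on the periods of $\beta$ over spheres.

\begin{definition}
The form $\beta$, or its class, is spherically integral if $\int_{S^2}f^*\beta\in\mathbb Z$ for every smooth map $f:S^2\to X$. We denote by $\mathcal S(X)\subset H^{1,1}_{BC}(X,\mathbb R)$ the real vector space spanned by the spherically integral classes.
\end{definition}

The space $\mathcal S(X)$ contains the Chern classes of line bundles and all classes vanishing on $\pi_2(X)$. It is stable under holomorphic pull-back. Our main result is the following.

\begin{theorem}\label{main}
Let $(X,\omega)$ be a compact Hermitian manifold of complex dimension $n$, and let $\beta$ be a smooth closed real $(1,1)$-form with $\{\beta\}\in\mathcal S(X)$. If $M_1(\beta)>0$, then $X$ is bimeromorphic to a compact K\"ahler manifold, $\{\beta\}$ contains a K\"ahler current, and
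$$
\Vol(\{\beta\})\geq\int_{X(\beta,\leq1)}\beta^n .
$$
\end{theorem}

Suppose that the image of $\pi_2(X)$ in $H_2(X,\mathbb Z)$ has rank at most one. Then the spherical periods of any class form a cyclic group, so every class is a real multiple of a spherically integral one. This gives:

\begin{corollary}\label{cor}
Conjecture \ref{conj} holds for every closed real $(1,1)$-form on every compact complex manifold $X$ such that the image of $\pi_2(X)\to H_2(X,\mathbb Z)$ has rank at most one.
\end{corollary}

\begin{remark}
This hypothesis is topological, so it applies to all complex structures on the underlying manifold. It covers aspherical manifolds, such as tori, nilmanifolds and solvmanifolds. It also covers compact quotients of complex Lie groups by discrete subgroups, Hopf and Calabi--Eckmann manifolds, and all products of these. The classes involved can be purely transcendental: a very general torus of dimension at least two has zero N\'eron--Severi group, while $\mathcal S(X)=H^{1,1}_{BC}(X,\mathbb R)$.
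\end{remark}

We also obtain inequalities in all degrees. The case $p=1$, $q=0$ below is the comparison studied on K\"ahler manifolds in \cite{LMMQ}.

\begin{theorem}\label{alldeg}
Let $(X,\omega)$ be a compact Hermitian manifold of complex dimension $n$, and let $\beta,\beta'$ be smooth representatives of the same class in $\mathcal S(X)$. If $0\leq p,q\leq n$, where $p$ is odd and $|p-q|=1$, then $M_p(\beta)\leq M_q(\beta')$.
\end{theorem}

The proof of Theorem \ref{main} has three steps. First, a spherically integral form is the curvature of a holomorphic line bundle $L$ on the universal covering $\tX$. The deck group $\Gamma$ acts on $L$ only projectively, but this suffices to count $L^2$ sections of $L^k$. Next, we show that the map defined by these sections has compact fibres once its base ideal is resolved. Contracting their components gives a compact complex space, and Hironaka's Chow lemma applied to that space gives a K\"ahler model of $X$. This step takes the place of mass concentration, and it needs no bound on mixed Monge--Amp\`ere masses. Finally, we compare the Bergman function with a quasi-plurisubharmonic envelope to estimate the volume.

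Several ingredients are borrowed. The trace is Atiyah's \cite{At76}. Its use for a bundle on which only a central extension of $\Gamma$ acts goes back to Gromov \cite{Gr91}; see also \cite{Ey99}. Morse inequalities on coverings are proved for $\Gamma$-equivariant bundles in \cite{TCM01} and \cite[\S3.6]{MM07}, and we follow Bismut's heat kernel method \cite{Bi87}. That $L^2$ sections force compactness of fibres is familiar from the theory of Shafarevich maps \cite{Gr91,Ko95}. The last step follows Berman \cite{Be09}.

As a first application, the volume counts holomorphic sections even when the class is transcendental. The notation is explained in Section \ref{sec:prelim}.

\begin{theorem}\label{L2vol}
Let $(X,\omega)$ be a compact Hermitian manifold of complex dimension $n$, and let $\beta$ be spherically integral. Then
$$
\Vol(\{\beta\})=\limsup_{k\to\infty}\frac{n!}{k^n}\dim_\Gamma H^0_{(2)}(\tX,L^k).
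$$
\end{theorem}

The second application concerns the conjecture of Demailly--P\u aun \cite{DP04} that a nef class with $\int_X\beta^n>0$ contains a K\"ahler current. Following Pang--Sun--Wang--Zhou \cite{PSWZ}, let $D(X,\beta)$ be the set of $\beta$-psh functions which locally, up to a smooth function, lie in B\l ocki's domain of definition of the Monge--Amp\`ere operator.

\begin{theorem}\label{DP}
Let $(X,\omega)$ be a compact Hermitian manifold of complex dimension $n$. Let $\{\beta\}\in\mathcal S(X)$ be a nef class with $\int_X\beta^n>0$ and $D(X,\beta)\neq\emptyset$. Then $\{\beta\}$ contains a K\"ahler current.
\end{theorem}

For classes in $\mathcal S(X)$, this improves the last theorem of \cite{PSWZ}. That theorem also requires a pluriclosed metric, a positive lower volume and a pluripolar unbounded locus.

\begin{remark}
We do not settle Conjecture \ref{conj} in general. For a class outside $\mathcal S(X)$, no nearby class has a non-zero multiple that is the curvature of a line bundle on $\tX$, and our method does not apply. We also do not remove the hypothesis on singularities from Theorem \ref{DP}.
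\end{remark}

\section{Preliminary}\label{sec:prelim}

Throughout, $(X,\omega)$ is a compact connected Hermitian manifold of complex dimension $n$. We write $dd^c=\frac{i}{2\pi}\partial\db$ and $dV=\omega^n/n!$.

\subsection{Morse integrals and volumes}
Consider the function on Hermitian matrices that equals the determinant when the index is at most $q$, and zero otherwise. It is continuous. Hence $M_q$ is continuous under uniform convergence of forms. Clearly $M_q(c\beta)=c^nM_q(\beta)$ for $c>0$.

A K\"ahler current is a closed $(1,1)$-current $T\geq\varepsilon\omega$ with $\varepsilon>0$. It has logarithmic poles if $\mu^*T=\beta_1+[E]$ for some modification $\mu:X_1\to X$, where $X_1$ is smooth, $\beta_1$ is a smooth semi-positive form and $E$ is an effective $\mathbb R$-divisor. As in \cite{BDPP}, $\Vol(\{\beta\})$ is the supremum of $\int_{X_1}\beta_1^n$ over all such $T\in\{\beta\}$. It is zero if the class contains no K\"ahler current.

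Let $\tau:X_1\to X$ be a modification. A K\"ahler current with logarithmic poles in $\tau^*\{\beta\}$ is the pull-back of its direct image, which is a K\"ahler current in $\{\beta\}$. Therefore
\begin{equation}\label{eq:mod}
\Vol(\{\beta\})\geq\Vol(\tau^*\{\beta\}).
\end{equation}

We use the following known facts, in which $\langle\cdot\rangle$ is the non-pluripolar product.

\begin{theorem}\label{known}
Let $X_1$ be a compact K\"ahler manifold of dimension $n$.
\begin{enumerate}
\item \cite{Bou02} The volume is continuous on $H^{1,1}(X_1,\mathbb R)$.
\item \cite{BEGZ} If $\theta$ is a smooth closed real $(1,1)$-form and $u$ is $\theta$-psh, then $\int_{X_1}\langle(\theta+dd^cu)^n\rangle\leq\Vol(\{\theta\})$.
\item \cite{DT21} If moreover $u\leq0$, then $\one_{\{u=0\}}\langle(\theta+dd^cu)^n\rangle=\one_{\{u=0\}}\theta^n$.
\end{enumerate}
\end{theorem}

\subsection{The line bundle on the universal covering}
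Let $\pi:\tX\to X$ be the universal covering, with deck group $\Gamma$ and the complete metric $\pi^*\omega$.

\begin{lemma}\label{bundle}
If $\beta$ is spherically integral, there is a Hermitian holomorphic line bundle $(L,h)$ on $\tX$ with $c_1(L,h)=\pi^*\beta$. Every $g\in\Gamma$ lifts to a holomorphic isometry $\hat g$ of $L$, unique up to a constant of modulus one.
\end{lemma}

\begin{proof}
By the Hurewicz theorem, $H_2(\tX,\mathbb Z)\simeq\pi_2(X)$. So $\pi^*\beta$ has integral periods, and it is the Chern form of a unitary connection on a Hermitian line bundle $L$. The curvature has type $(1,1)$, so the connection defines a holomorphic structure.

The bundle $g^*L\otimes L^{-1}$ is unitary flat and $\tX$ is simply connected. It therefore has a parallel section of norm one, unique up to a constant. This section is the required lift.
\end{proof}

Let $G$ be the group of all these lifts. It is a central extension of $\Gamma$ by the circle. It acts unitarily on the spaces $L^2_{0,q}(\tX,L^k)$ and commutes with $\db$. From now on, ``equivariant'' refers to $G$.

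\subsection{Von Neumann dimensions}
Fix a relatively compact Borel fundamental domain $F\subset\tX$. For a bounded equivariant operator $A\geq0$ on one of the above spaces, put
$$
\Tr_\Gamma A:=\Tr(\one_FA\one_F)\in[0,+\infty].
$$
If $A$ has a smooth kernel, this equals $\int_F\tr A(x,x)\,dV$. For a closed invariant subspace $E$, we define $\dim_\Gamma E$ as the $\Gamma$-trace of the orthogonal projection onto $E$.

\begin{lemma}\label{trace}
Let $A$ be a bounded equivariant operator between two such $L^2$ spaces, defined by any invariant metrics. Then $\Tr_\Gamma(A^*A)=\Tr_\Gamma(AA^*)$. Consequently, if there is a bounded equivariant injection $E\to E'$ between closed invariant subspaces, then $\dim_\Gamma E\leq\dim_\Gamma E'$.
\end{lemma}

\begin{proof}
Conjugation by $\hat g$ preserves Hilbert--Schmidt norms and sends $\one_F$ to $\one_{gF}$. Hence
$$
\Tr_\Gamma(A^*A)=\sum_{g\in\Gamma}\|\one_{gF}A\one_F\|_{HS}^2
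=\sum_{g\in\Gamma}\|\one_FA\one_{g^{-1}F}\|_{HS}^2=\Tr_\Gamma(AA^*).
$$
For the second statement, apply the first to the partial isometry in the polar decomposition of the injection.
\end{proof}

The same proof works if one of the two spaces lives on $X_1\times_X\tX$, where $X_1\to X$ is a modification, with the preimage of $F$ as fundamental domain.

\section{Morse inequalities on the universal covering}

In this section $\beta$ is spherically integral and $L$ is given by Lemma \ref{bundle}. Our aim is to count the $L^2$ holomorphic sections of $L^k$.

Let $D_k=\db+\db^*$ act on $L^k$-valued forms. By completeness, $D_k$ and its powers are essentially self-adjoint, and $e^{isD_k}$ has finite propagation speed, bounded independently of $k$ \cite{Che73}. Let $\Box_k^q$ be the restriction of $D_k^2$ to $(0,q)$-forms, and set
$$
h_k^q:=\dim_\Gamma\ker\Box_k^q,\qquad H_k:=\ker\Box_k^0=H^0_{(2)}(\tX,L^k).
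$$
The Bergman function $B_k(x):=\sup\{|s(x)|^2_{h^k}: s\in H_k,\ \|s\|\leq1\}$ is $\Gamma$-invariant. We view it as a function on $X$, so that
\begin{equation}\label{eq:B}
n!\,h_k^0=\int_XB_k\,\omega^n .
\end{equation}

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\beta$ with respect to $\omega$. For $t>0$ put
$$
e_q(t,x):=\sum_{|J|=q}\ \prod_{j\in J}\frac{\lambda_j}{e^{2\pi t\lambda_j}-1}\prod_{j\notin J}\frac{\lambda_j}{1-e^{-2\pi t\lambda_j}},
$$
where the factors are extended continuously to $\lambda_j=0$. As $t\to\infty$,
\begin{equation}\label{eq:t}
e_q(t,\cdot)\,\omega^n\longrightarrow(-1)^q\one_{X(\beta,q)}\beta^n\quad\text{uniformly on }X.
\end{equation}

\begin{proposition}\label{heat}
For fixed $t>0$, we have $k^{-n}\tr e^{-t\Box_k^q/k}(x,x)\to e_q(t,\pi(x))$ as $k\to\infty$, uniformly on $\tX$.
\end{proposition}

\begin{proof}
For a Hermitian holomorphic line bundle on a compact Hermitian manifold, this is Bismut's theorem \cite{Bi87}, \cite[Theorem 1.6.1]{MM07}. We reduce to that case by the usual localization.

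By invariance it suffices to treat $x\in\overline F$. Each point of $\overline F$ has a coordinate ball on which $\pi^*\omega$ and $(L,h)$ agree with a Hermitian metric on $\mathbb P^n$ and a smooth metric on the trivial bundle over $\mathbb P^n$. Such a model is obtained by cutting off the local weight of $h$. Finitely many of these balls cover $\overline F$.

Let $\chi$ be an even cut-off function, equal to $1$ near $0$ and with small support. Inserting $\chi+(1-\chi)$ in the formula
$$
e^{-ta^2/k}=\sqrt{\frac{k}{4\pi t}}\int_{\mathbb R}e^{-ks^2/4t}e^{isa}\,ds
$$
gives $e^{-ta^2/k}=\phi_k(a)+\psi_k(a)$. By finite propagation speed, the kernel of $\phi_k(D_k)$ at $(x,x)$ is the same on $\tX$ as on one of the compact models.

Integration by parts gives $\sup_a(1+|a|)^m|\psi_k(a)|=O(k^{-\infty})$ for every $m$. In a local unitary frame, $D_k$ is a fixed elliptic operator plus $k$ times a fixed operator of order zero. Local elliptic and Sobolev estimates therefore give
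$$
|v(x)|\leq Ck^{n+1}\sum_{j\leq n+1}\|D_k^jv\|.
$$
Applying this in both variables shows that the kernel of $\psi_k(D_k)$ is $O(k^{-\infty})$ on the diagonal, both on $\tX$ and on the models. The result follows.
\end{proof}

\begin{theorem}\label{morse}
The following statements hold.
\begin{enumerate}
\item For $0\leq q\leq n$,
$$
\sum_{j=0}^q(-1)^{q-j}h_k^j\leq(-1)^q\frac{k^n}{n!}M_q(\beta)+o(k^n).
$$
In particular, $h_k^0\geq\frac{k^n}{n!}M_1(\beta)-o(k^n)$.
\item There is a constant $C_0$ with $B_k\leq C_0k^n$, and $\limsup_kk^{-n}B_k\,\omega^n\leq\one_{X(\beta,0)}\beta^n$ pointwise.
\item The numbers $h_k^q$ do not change when $h$ is replaced by $he^{-\varphi\circ\pi}$ with $\varphi\in C^\infty(X,\mathbb R)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The orthogonal decomposition
$$
L^2_{0,q}=\ker\Box_k^q\oplus\overline{\im\db}\oplus(\ker\db)^\perp
$$
is invariant under $G$ and under the heat operator. Let $r_q\geq0$ be the $\Gamma$-trace of $e^{-t\Box_k^q/k}$ on the last summand, and put $r_{-1}=0$.

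The polar decomposition of $\db$ gives an equivariant isometry $U$ from $(\ker\db)^\perp$ in degree $q$ onto $\overline{\im\db}$ in degree $q+1$. It intertwines $\db^*\db$ and $\db\,\db^*$. Lemma \ref{trace}, applied to $Ue^{-t\Box_k^q/2k}$, shows that the heat operator on $\overline{\im\db}$ in degree $q+1$ also has $\Gamma$-trace $r_q$. Hence
$$
\Tr_\Gamma e^{-t\Box_k^q/k}=h_k^q+r_{q-1}+r_q,
$$
and all these terms are finite. It follows that
$$
\sum_{j=0}^q(-1)^{q-j}h_k^j\leq\sum_{j=0}^q(-1)^{q-j}\Tr_\Gamma e^{-t\Box_k^j/k}.
$$
Divide by $k^n$. Let $k\to\infty$ using Proposition \ref{heat}, and then let $t\to\infty$ using \eqref{eq:t}.

(2) The projection onto $H_k$ is dominated by $e^{-t\Box_k^0/k}$. So $B_k(x)\leq e^{-t\Box_k^0/k}(x,x)$, and we conclude in the same way.

(3) The new metric is $G$-invariant and defines equivalent $L^2$ norms. The two harmonic spaces are then closed invariant complements of the same subspace $\overline{\im\db}$ in $\ker\db$. Projection along $\overline{\im\db}$ is a bounded equivariant isomorphism between them, and Lemma \ref{trace} applies.
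\end{proof}

\begin{proof}[Proof of Theorem \ref{alldeg}]
Write $\beta'=\beta+dd^c\varphi$. Suppose first that $\beta$ is spherically integral, and put $\chi_r:=\sum_{j\leq r}(-1)^jh_k^j$. Since $p$ is odd and $|p-q|=1$, we have $\chi_p\leq\chi_q$. Parts (1) and (3) of Theorem \ref{morse} give
$$
\frac{k^n}{n!}M_p(\beta)-o(k^n)\leq\chi_p\leq\chi_q\leq\frac{k^n}{n!}M_q(\beta')+o(k^n),
$$
which proves this case.

In general, $\beta=\sum_ja_j\beta_j+dd^c\psi$ with $a_j\in\mathbb R$ and finitely many spherically integral forms $\beta_j$. Approximating the $a_j$ by rational numbers, we obtain forms $\beta^{(l)}$ and positive integers $N_l$ such that
\begin{equation}\label{eq:approx}
\beta^{(l)}\to\beta\ \text{ smoothly},\qquad N_l\beta^{(l)}\ \text{ is spherically integral}.
\end{equation}
By homogeneity, $M_p(\beta^{(l)})\leq M_q(\beta^{(l)}+dd^c\varphi)$. Now let $l\to\infty$.
\end{proof}

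\section{Constructing a K\"ahler model}

Let $\beta$ again be spherically integral. In this section we prove:

\begin{theorem}\label{model}
If $\limsup_kk^{-n}h_k^0>0$, then there is a modification $X''\to X$ with $X''$ a compact K\"ahler manifold.
\end{theorem}

\subsection{The rank of the linear system}
We begin with a version of Siegel's lemma.

\begin{lemma}\label{siegel}
Under the hypothesis of Theorem \ref{model}, there are an integer $k$ and sections $s_0,\dots,s_n\in H_k$, with $s_0\neq0$, such that
$$
d(s_1/s_0)\wedge\dots\wedge d(s_n/s_0)\not\equiv0 .
$$
\end{lemma}

\begin{proof}
Suppose not. Cover $\overline F$ by finitely many coordinate balls $U_i=\{|z|<1\}$, such that the chart and a holomorphic frame of $L$ are defined near $\{|z|\leq6\}$. The constants below do not depend on $k$.

Fix $k$ with $H_k\neq0$, and fix $0\neq s_0\in H_k$. Choose a maximal family $f_j=s_j/s_0$, $1\leq j\leq r$, with $s_j\in H_k$ and generically independent differentials. By assumption $r\leq n-1$. Pick $a\in U_i$ at which $s_0\neq0$ and the $df_j$ are independent.

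By maximality, $d(s/s_0)\wedge df_1\wedge\dots\wedge df_r=0$ for every $s\in H_k$. So near $a$ the quotient $s/s_0$ is a holomorphic function of $f_1,\dots,f_r$. The closed subspace $H'\subset H_k$ of sections vanishing to order at least $m$ at $a$ therefore has codimension at most $m^{n-1}$.

Let $s\in H'$ have norm one. By the mean value inequality, its expression in the frame is bounded by $e^{Ck}$ on $\{|z|\leq5\}$. Since
$$
U_i\subset\{|z-a|<2\}\subset\{|z-a|<4\}\subset\{|z|<5\},
$$
the Schwarz lemma gives $|s|_{h^k}\leq2^{-m}e^{C'k}$ on $U_i$. For $m=C''k$, with $C''$ a large integer, the Bergman function of $H'$ is thus at most $1$ on $U_i$.

The Bergman function of the orthogonal complement of $H'$ has total integral at most $m^{n-1}$. Hence $\int_{U_i}B_k\,dV=O(k^{n-1})$. Summing over $i$ gives $h_k^0=O(k^{n-1})$, a contradiction.
\end{proof}

\subsection{Compactness of the fibres}
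Fix $k$ as in Lemma \ref{siegel} and write $H=H_k$. The sections in $H$ generate a coherent ideal sheaf on $\tX$. It is $\Gamma$-invariant, so it is the pull-back of a coherent ideal $\mathcal J$ on $X$. Take a modification $\mu:X'\to X$ with $X'$ smooth and $\mathcal J\cdot\mathcal O_{X'}=\mathcal O(-E)$, where $E$ has normal crossing support. Put $Z:=X'\times_X\tX$. It is a modification of $\tX$ and a Galois covering of $X'$ with group $\Gamma$.

After division by the equation of $E$, the space $H$ becomes a base point free space of sections of $\mu^*L^k\otimes\mathcal O(-E)$ on $Z$. In a local frame, the evaluations $\ev_z\in H^*$ are locally bounded, by the maximum principle on polydiscs. They depend weakly holomorphically on $z$, hence holomorphically. We obtain an equivariant holomorphic map
$$
\Phi:Z\to\mathbb P(H^*),\qquad z\mapsto[\ev_z].
$$

The form $\theta:=dd^c\log\|\ev_z\|^2$ is the pull-back of the Fubini--Study form. It is smooth, closed, semi-positive and $\Gamma$-invariant, so it descends to $X'$. Its kernel is $\ker d\Phi$. By Lemma \ref{siegel}, the set where $\Phi$ is not an immersion is the preimage of a proper analytic subset $\Sigma\subset X'$.

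For a unit vector $s\in H$, define a smooth function on $Z$ by
$$
f_s(z):=\frac{|\ev_z(s)|^2}{\|\ev_z\|^2}\in[0,1].
$$

\begin{lemma}\label{proper}
For every $c>0$, the set $\{f_s\geq c\}$ is compact.
\end{lemma}

\begin{proof}
Let $K\subset Z$ be a compact set with $\Gamma K=Z$. For $z\in K$ we have $f_s(gz)=f_{\hat g^{-1}s}(z)$.

As $g$ leaves the finite subsets of $\Gamma$, the sections $\hat g^{-1}s$ tend weakly to zero. Indeed, $\langle\hat g^{-1}v,v'\rangle$ vanishes for all but finitely many $g$ if $v$ and $v'$ have compact support, and such sections are dense in $L^2$.

The unit functionals representing points of $\Phi(K)$ form a norm-compact subset of $H^*$. Bounded weak convergence is uniform on such a set. So $f_s<c$ on $gK$ for all but finitely many $g$.
\end{proof}

For $z\in Z$, choose a unit vector $s_z\in H$ with $f_{s_z}(z)=1$, and write $f_z:=f_{s_z}$. By the equality case of the Cauchy--Schwarz inequality, $\{f_z=1\}=\Phi^{-1}(\Phi(z))$. Thus every fibre of $\Phi$ is a compact analytic set.

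\subsection{The contraction}

\begin{proposition}\label{contract}
There are a compact normal complex space $Y$ and a bimeromorphic morphism $q:X'\to Y$ such that the composite $Z\to Y$ is constant on each connected component of each fibre of $\Phi$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We show that $W_z:=\{f_z>1/2\}$ is holomorphically convex.

This open set is a union of fibres of $\Phi$, and it is relatively compact by Lemma \ref{proper}. Complete $s_z$ to an orthonormal basis $s_z,\sigma_1,\sigma_2,\dots$ of $H$. On $\{f_z>0\}$, the map $\Psi:=(\sigma_j/s_z)_j$ is holomorphic with values in $\ell^2$, and $f_z=(1+\|\Psi\|^2)^{-1}$. Hence $W_z=\{\|\Psi\|<1\}$.

A sequence in $W_z$ with no accumulation point in $W_z$ has a subsequence converging to a point $w$ with $\|\Psi(w)\|=1$. The function $(1-\langle\Psi,\Psi(w)\rangle)^{-1}$ is holomorphic on $W_z$ and unbounded along this subsequence. This proves the claim.

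\textbf{Step 2.} We contract the components of the fibres in $Z$.

By the Remmert reduction theorem \cite{Car60}, there is a proper surjective holomorphic map $p_z:W_z\to Y_z$ onto a normal Stein space, with connected fibres and $(p_z)_*\mathcal O_{W_z}=\mathcal O_{Y_z}$. Both $p_z$ and $\Psi$ are constant on connected compact analytic subsets of $W_z$. So the fibres of $p_z$ are exactly the connected components of the fibres of $\Phi$ in $W_z$.

Let $p:Z\to\widetilde Y$ be the quotient of $Z$ by the connected components of the fibres of $\Phi$, with the quotient topology and the sheaf $p_*\mathcal O_Z$. The spaces $Y_z$ form an open cover of $\widetilde Y$. The quotient is Hausdorff: two points with different values of $\Phi$ are separated by $\Phi$, and two points with the same value lie in one $Y_z$. So $\widetilde Y$ is a normal complex space, and $p$ is proper.

\textbf{Step 3.} We descend to $X'$.

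The group $\Gamma$ permutes the fibres of $p$, so it acts holomorphically on $\widetilde Y$. The action is properly discontinuous because $p$ is proper and surjective. By Cartan's theorem \cite{Car57}, $Y:=\widetilde Y/\Gamma$ is a normal complex space. The induced map $q:X'\to Y$ is holomorphic and surjective, so $Y$ is compact.

A point of $Z$ over $X'\setminus\Sigma$ is isolated in its $\Phi$-fibre, so it is a whole fibre of $p$. Thus $q^{-1}(q(x))=\{x\}$ for $x\notin\Sigma$. It follows that $q$ maps $X'\setminus\Sigma$ bijectively onto the complement of the analytic set $q(\Sigma)$. Since $Y$ is normal, this bijection is biholomorphic, and $q$ is bimeromorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Hironaka's Chow lemma \cite{Hi75} says that a bimeromorphic morphism between compact reduced complex spaces is dominated by a finite composition of blow-ups of the target. Apply it to $q$ and resolve singularities. We get a modification $\sigma:X''\to X'$, with $X''$ smooth, such that $\nu:=q\circ\sigma$ is a projective morphism.

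Let $A$ be a $\nu$-ample line bundle on $X''$. Every point of $Y$ has a neighborhood $O$ such that $A$ has a metric of positive curvature on $\nu^{-1}(O)$. We shall glue these metrics so that the curvature stays positive on $\ker\sigma^*\theta$. We work on $Z'':=X''\times_X\tX$, and keep the same notation for objects pulled back to $Z''$.

Fix $z\in Z$. The set $\{f_z=1\}$ has finitely many connected components, and each maps to a point of $Y$. So $A$ has a metric $h_z$ of positive curvature over a neighborhood of $\{f_z=1\}$. By Lemma \ref{proper}, this neighborhood contains $\{f_z\geq1-\varepsilon_z\}$ for some $\varepsilon_z\in(0,1)$. Let $\chi_z\geq0$ be a smooth function of $f_z$, positive at $z$ and supported in $\{f_z>1-\varepsilon_z\}$. Its support is compact.

Choose finitely many points $z_i$ such that the $\Gamma$-translates of the sets $\{\chi_{z_i}>0\}$ cover $Z$. Put
$$
\rho_{i,g}:=\frac{g^*\chi_{z_i}}{\sum_{j,g'}g'^*\chi_{z_j}},\qquad
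h_A:=\prod_{i,g}(g^*h_{z_i})^{\rho_{i,g}} .
$$
The sum and the product are locally finite, and $\sum\rho_{i,g}=1$. So $h_A$ is a smooth $\Gamma$-invariant metric, and it descends to $X''$. Let $\eta$ be its Chern form.

Let $v\neq0$ be a $(1,0)$-vector on $Z''$ in the kernel of $\sigma^*\theta$, so that $d\Phi(v)=0$. Each $f_s$ is the composite of the holomorphic map $\Phi$ with a smooth function. Hence $\partial f_s(v)=0$ and $\partial\db f_s(v,\bar v)=0$. Locally, each $\rho_{i,g}$ is a smooth function of finitely many $f_s$, so it satisfies the same two identities. All terms containing derivatives of the $\rho_{i,g}$ therefore drop out, and, viewing $(1,1)$-forms as Hermitian forms,
$$
\eta(v,v)=\sum_{i,g}\rho_{i,g}\,c_1(A,g^*h_{z_i})(v,v)>0 .
$$

Thus $\eta$ is positive on the kernel of the semi-positive form $\sigma^*\theta$. By compactness of the unit sphere bundle of $X''$, the closed form $\sigma^*\theta+\varepsilon\eta$ is positive definite for small $\varepsilon>0$. So $X''$ is K\"ahler.
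\end{proof}

\section{K\"ahler currents and the volume estimate}

In this section we bound the number of sections by the volume, and complete the proof of the main theorem.

\begin{proposition}\label{upper}
Let $\beta$ be spherically integral, and let $\tau:X''\to X$ be any modification with $X''$ a compact K\"ahler manifold. Then
$$
M_1(\beta)\leq\limsup_{k\to\infty}\frac{n!}{k^n}h_k^0\leq\Vol(\tau^*\{\beta\}).
$$
\end{proposition}

\begin{proof}
The first inequality follows from Theorem \ref{morse}(1). For the second we may assume that $H_k\neq0$ for some $k$.

For every such $k$, the function $u_k:=\frac1k\log(B_k/(C_0k^n))$ is $\beta$-psh on $X$. It is non-positive by Theorem \ref{morse}(2). Hence the envelope
$$
V_\beta:=\sup\{u\in\operatorname{PSH}(X,\beta):u\leq0\}
$$
is a $\beta$-psh function, and $B_k\leq C_0k^ne^{kV_\beta}$ for all $k$. In particular $k^{-n}B_k\to0$ on $\{V_\beta<0\}$.

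The functions $k^{-n}B_k$ are uniformly bounded. By \eqref{eq:B}, Fatou's lemma and Theorem \ref{morse}(2),
$$
\limsup_{k\to\infty}\frac{n!}{k^n}h_k^0\leq\int_{\{V_\beta=0\}\cap X(\beta,0)}\beta^n .
$$
Pull this integral back to $X''$. By Theorem \ref{known}(3), applied to $\tau^*\beta$ and $V_\beta\circ\tau$, it is at most
$$
\int_{X''}\big\langle(\tau^*\beta+dd^c(V_\beta\circ\tau))^n\big\rangle .
$$
By Theorem \ref{known}(2), this is at most $\Vol(\tau^*\{\beta\})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\beta^{(l)}$ and $N_l$ as in \eqref{eq:approx}. For large $l$ we have $M_1(N_l\beta^{(l)})>0$. Theorems \ref{morse}(1) and \ref{model}, applied to one such form, give a modification $\tau:X''\to X$ with $X''$ compact K\"ahler.

Keep $\tau$ fixed, and apply Proposition \ref{upper} to every $N_l\beta^{(l)}$. By homogeneity,
$$
M_1(\beta^{(l)})\leq\Vol(\tau^*\{\beta^{(l)}\}).
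$$
Let $l\to\infty$. Theorem \ref{known}(1) and \eqref{eq:mod} give
$$
0<M_1(\beta)\leq\Vol(\tau^*\{\beta\})\leq\Vol(\{\beta\}).
$$
By the definition of the volume, $\{\beta\}$ contains a K\"ahler current.
\end{proof}

\section{Applications}

\subsection{The volume as a von Neumann dimension}

\begin{proof}[Proof of Theorem \ref{L2vol}]
Put $v:=\limsup_kn!\,k^{-n}h_k^0$. If $v>0$, then Theorem \ref{model}, Proposition \ref{upper} and \eqref{eq:mod} give $v\leq\Vol(\{\beta\})$. If $v=0$, this inequality is trivial.

Conversely, let $T\in\{\beta\}$ be a K\"ahler current with $\mu^*T=\beta_1+[E]$ on a modification $\mu:X_1\to X$. Write $E=\sum a_jE_j$, and fix a smooth Chern form $\gamma_j$ of $\mathcal O(E_j)$. For rational numbers $a_j'\geq0$, put
$$
E':=\sum a_j'E_j,\qquad\beta_1':=\beta_1+\sum(a_j-a_j')\gamma_j .
$$
Choose $m\geq1$ such that $mE'$ is integral.

A modification of manifolds preserves the fundamental group, so $X_1\times_X\tX$ is the universal covering of $X_1$. On it, $m\beta_1'$ is the Chern form of a $G$-invariant metric on $L_1:=\mu^*L^m\otimes\mathcal O(-mE')$.

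Multiply an $L^2$ holomorphic section of $L_1^k$ by the canonical section of $\mathcal O(kmE')$, and descend the product to $\tX$. Since $\mu^*dV$ is bounded by a smooth volume form on $X_1$, this is a bounded equivariant injection into $H_{km}$. Lemma \ref{trace} and Theorem \ref{morse}(1), applied on $X_1$, give $v\geq M_1(\beta_1')$.

Letting $a_j'\to a_j$, we obtain $v\geq M_1(\beta_1)=\int_{X_1}\beta_1^n$. Taking the supremum over $T$ gives $v\geq\Vol(\{\beta\})$.
\end{proof}

\subsection{Nef classes with mild singularities}
We recall some facts about the Cegrell classes $\mathcal F(\Omega)\subset\mathcal E(\Omega)$ of a ball $\Omega$ \cite{Ceg04,Bl06}. The class $\mathcal E(\Omega)$ is a convex cone, and it consists of the negative functions in the domain of definition of the Monge--Amp\`ere operator. On any relatively compact open subset, a function in $\mathcal E(\Omega)$ coincides with a function in $\mathcal F(\Omega)$. If $w\in\mathcal F(\Omega)$ and $w'$ is psh with $w\leq w'\leq0$, then $w'\in\mathcal F(\Omega)$ and
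$$
\int_\Omega(dd^cw')^n\leq\int_\Omega(dd^cw)^n<+\infty .
$$

\begin{proof}[Proof of Theorem \ref{DP}]
Fix $u\in D(X,\beta)$ with $u\leq-1$, and let $0<\varepsilon<1$.

\textbf{Step 1.} We choose smooth potentials lying above $u$.

Since $\{\beta\}$ is nef, there is a smooth $\psi\leq-1$ with $\beta+dd^c\psi\geq-\frac\varepsilon2\omega$. The function $\max(u,\psi)$ is bounded and $(\beta+\frac\varepsilon2\omega)$-psh. By Demailly's regularization theorem \cite{Dem92}, a bounded quasi-psh function is a decreasing limit of smooth functions with arbitrarily small loss of positivity. So there is a smooth $u_\varepsilon$ such that
$$
u\leq u_\varepsilon\leq0,\qquad\beta_\varepsilon:=\beta+dd^cu_\varepsilon\geq-\varepsilon\omega .
$$

\textbf{Step 2.} We show that $\int_X(\beta_\varepsilon+2\omega)^n\leq C$, with $C$ independent of $\varepsilon$.

Let $\Omega'\Subset\Omega$ be small coordinate balls. Choose a smooth $\rho\leq0$ with $dd^c\rho\geq\beta+2\omega$ and $u+\rho\in\mathcal E(\Omega)$. Let $w\in\mathcal F(\Omega)$ coincide with $u+\rho$ on $\Omega'$. Then $w':=\max(w,u_\varepsilon+\rho)$ equals $u_\varepsilon+\rho$ on $\Omega'$, and
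$$
\int_{\Omega'}(\beta_\varepsilon+2\omega)^n\leq\int_\Omega(dd^cw')^n\leq\int_\Omega(dd^cw)^n .
$$
Finitely many balls $\Omega'$ cover $X$, which gives the bound.

\textbf{Step 3.} We estimate the Morse integral of $\beta_\varepsilon$.

Each eigenvalue $\lambda$ of $\beta_\varepsilon$ satisfies $\lambda\geq-\varepsilon$, and hence $\max(1,|\lambda|)\leq\lambda+2$. At a point of index at least two, two eigenvalues have modulus at most $\varepsilon$. At such a point,
$$
|\beta_\varepsilon^n|\leq\varepsilon^2(\beta_\varepsilon+2\omega)^n .
$$
Since $\beta$ is closed, $\int_X\beta_\varepsilon^n=\int_X\beta^n$. Step 2 now gives
$$
M_1(\beta_\varepsilon)\geq\int_X\beta^n-C\varepsilon^2 .
$$
The right-hand side is positive for small $\varepsilon$. Theorem \ref{main}, applied to $\beta_\varepsilon$, gives a K\"ahler current in $\{\beta\}$.
\end{proof}

\begin{thebibliography}{TCM01}

\bibitem[At76]{At76} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976).

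\bibitem[Be09]{Be09} R. Berman, \emph{Bergman kernels and equilibrium measures for line bundles over projective manifolds}, Amer. J. Math. 131 (2009).

\bibitem[Bi87]{Bi87} J.-M. Bismut, \emph{Demailly's asymptotic Morse inequalities: a heat equation proof}, J. Funct. Anal. 72 (1987).

\bibitem[Bl06]{Bl06} Z. B\l ocki, \emph{The domain of definition of the complex Monge--Amp\`ere operator}, Amer. J. Math. 128 (2006).

\bibitem[Bou02]{Bou02} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[BEGZ]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).

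\bibitem[BGL]{BGL} S. Boucksom, V. Guedj and C. H. Lu, \emph{Volumes of Bott--Chern classes}, arXiv:2406.01090.

\bibitem[Car57]{Car57} H. Cartan, \emph{Quotient d'un espace analytique par un groupe d'automorphismes}, in Algebraic Geometry and Topology, Princeton University Press, 1957.

\bibitem[Car60]{Car60} H. Cartan, \emph{Quotients of complex analytic spaces}, in Contributions to Function Theory, Tata Institute, Bombay, 1960.

\bibitem[Ceg04]{Ceg04} U. Cegrell, \emph{The general definition of the complex Monge--Amp\`ere operator}, Ann. Inst. Fourier 54 (2004).

\bibitem[Che73]{Che73} P. R. Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. 12 (1973).

\bibitem[Ch16]{Ch16} I. Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016).

\bibitem[Dem85]{Dem85} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier 35 (1985).

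\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[DP04]{DP04} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

\bibitem[DT21]{DT21} E. Di Nezza and S. Trapani, \emph{Monge--Amp\`ere measures on contact sets}, Math. Res. Lett. 28 (2021).

\bibitem[Ey99]{Ey99} P. Eyssidieux, \emph{Syst\`emes lin\'eaires adjoints $L^2$}, Ann. Inst. Fourier 49 (1999).

\bibitem[Gr91]{Gr91} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).

\bibitem[GL22]{GL22} V. Guedj and C. H. Lu, \emph{Quasi-plurisubharmonic envelopes 2: Bounds on Monge--Amp\`ere volumes}, Algebr. Geom. 9 (2022).

\bibitem[Hi75]{Hi75} H. Hironaka, \emph{Flattening theorem in complex-analytic geometry}, Amer. J. Math. 97 (1975).

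\bibitem[Ko95]{Ko95} J. Koll\'ar, \emph{Shafarevich Maps and Automorphic Forms}, Princeton University Press, 1995.

\bibitem[LMMQ]{LMMQ} B. Liu, X. Ma, G. Marinescu and X. Qin, \emph{Strong transcendental holomorphic Morse inequality on compact K\"ahler manifolds}, arXiv:2612.11167.

\bibitem[MM07]{MM07} X. Ma and G. Marinescu, \emph{Holomorphic Morse Inequalities and Bergman Kernels}, Progress in Mathematics 254, Birkh\"auser, 2007.

\bibitem[PSWZ]{PSWZ} K. Pang, H. Sun, Z. Wang and X. Zhou, \emph{Degenerate complex Hessian type equations on compact Hermitian manifolds and applications}, arXiv preprint, December 2025.

\bibitem[Pop16]{Pop16} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016).

\bibitem[Siu84]{Siu84} Y.-T. Siu, \emph{A vanishing theorem for semipositive line bundles over non-K\"ahler manifolds}, J. Differential Geom. 19 (1984).

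\bibitem[TCM01]{TCM01} R. Todor, I. Chiose and G. Marinescu, \emph{Morse inequalities for covering manifolds}, Nagoya Math. J. 163 (2001).

\bibitem[Tos26]{Tos26} V. Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.

\bibitem[WN19]{WN19} D. Witt Nystr\"om, \emph{Duality between the pseudoeffective and the movable cone on a projective manifold}, with an appendix by S. Boucksom, J. Amer. Math. Soc. 32 (2019).

\bibitem[XZ26]{XZ26} M. Xia and K. Zhang, \emph{A counterexample to the bounded mass property}, arXiv:2608.21053.

\end{thebibliography}

\end{document}
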